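\documentclass[a4paper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\vv}{\mathbf{v}}
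\newcommand{\jj}{\mathbf{j}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cl}{\mathrm{Cl}_F^+}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\hc}{\mathrm{H}^q_{\mathrm{c}}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Uniqueness of $p$-adic $L$-functions for $\GL$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barrera Salazar and Williams attached a $p$-adic $L$-function to every small slope cuspidal eigenform for $\GL$ over a number field $F$, and left open the problem of characterising it by interpolation. We give such a characterisation for every number field, every prime $p$ and every small slope. We first show that their distribution is the bottom layer of an Euler system of ray class distributions, and that this system is bounded by an admissible Banach representation of $\GL(F\otimes\Q_p)$. We then prove that any such system is determined by its values at the twists of a single critical character. The proof uses neither $p$-adic families nor Leopoldt's conjecture. Its main ingredient is a local theorem: in an admissible unitary completion of an irreducible locally algebraic representation of $\GL$ over any $p$-adic field, the closure of each weight space has finite codimension.
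\end{abstract}

\section*{Introduction}

A $p$-adic $L$-function ought to be determined by the complex $L$-values that it interpolates. For a measure this is automatic. For an unbounded distribution it is not, and one imposes a growth condition as well. By the theorem of Amice--V\'elu and Vishik \cite{AV75,Vis76}, a distribution of order $h$ on $\Z_p^\times$ is determined by its values on locally polynomial functions of degree at most $h$. This characterises the $p$-adic $L$-function of a small slope modular form, and it is the usual way to show that two constructions give the same function.

In \cite{BW}, Barrera Salazar and Williams constructed $p$-adic $L$-functions for small slope cuspidal eigenforms over an arbitrary number field $F$. Here the growth condition no longer suffices. The order of the distribution on the ray class group involves the slopes at all primes above $p$ together, and there may be far fewer infinity types of Hecke characters than there are directions in that group. In \cite[\S12]{BW} they explain this for $F=\Q(\sqrt[3]{2})$, and they leave open the problem of finding a notion of admissibility that gives uniqueness.

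Uniqueness is known over imaginary quadratic fields (see \cite{Loe14,Wil17}). Over totally real fields it is known under Leopoldt's conjecture when the total slope is less than the number of critical points (see \cite[Prop.\ 6.25]{BDW}). For larger slopes, Bergdall and Hansen \cite{BH} characterise their construction by its variation in $p$-adic families, again for totally real fields and under Leopoldt's conjecture. That method needs a dense set of classical points, which is not expected to exist in general when $F$ has a complex place \cite{CM09}. In this paper we solve the uniqueness problem for all of the eigenforms considered in \cite{BW}.

\subsection*{Summary of the results}

Let $\Phi$ be a small slope cuspidal eigenform over $F$ of weight $\lambda$ and level $\n$, where $(p)\mid\n$, and put $F_p=F\otimes\Q_p$. We make two changes to the classical formulation.

The first is to allow tame ramification. An \emph{Euler system of distributions} is a collection of distributions $\mu_\m$ on the ray class groups $\Cl(\m p^\infty)$, for squarefree $\m$ prime to $\n$, which are compatible up to the Euler factors of $\Phi$ (Definition \ref{def:euler}). As $\m$ grows, the global units disappear, and these groups see more and more of $(\OO_F\otimes\Z_p)^\times$.

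The second is to measure growth by representation theory. The form $\Phi$ gives a locally algebraic representation $\pi\otimes V_\lambda$ of $\GL(F_p)$. A unitary completion of it gives a seminorm on functions on $F_p$. We call an Euler system \emph{admissible} if, for large $\m$, it is bounded by the seminorm attached to some completion that is admissible in the sense of Schneider and Teitelbaum (Definition \ref{def:admissible}). The completion is not part of the data, so the condition depends only on $\lambda$ and on the local component of $\Phi$ at $p$.

\begin{introthm}
The $p$-adic $L$-function of $\Phi$ is the bottom layer of an admissible Euler system of distributions. The values of this system at critical characters are explicit multiples of the critical $L$-values of $\Phi$.
\end{introthm}

\begin{introthm}
There is only one admissible Euler system of distributions with this interpolation property. In fact, an admissible Euler system is determined by its values at the critical characters of any one infinity type.
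\end{introthm}

See Theorem \ref{thm:main} for the precise statement. In even weight, for example, the twisted central values alone determine the $p$-adic $L$-function, even when the slope is as large as the control theorem allows. No growth condition of order at least one has this property (see Section \ref{sec:remarks}). The reason that admissibility does is the following local result, proved as Theorem \ref{thm:weight}.

\begin{introthm}
Let $K/\Q_p$ be finite, and let $\cB$ be an admissible unitary completion of an absolutely irreducible locally algebraic representation $\pi\otimes V$ of $\GL(K)$. For every weight vector $v\in V$, the closure of $\pi\otimes v$ has finite codimension in $\cB$.
\end{introthm}

This is an analogue of the theorems of Perrin-Riou and Berger on universal norms \cite{PR00,Ber05}. As there is no $p$-adic Langlands correspondence for general $K$, we prove it by a direct study of the reductions of $\cB$ modulo $p^r$. Our starting point is Pa\v{s}k\={u}nas' method for producing pro-$p$ Iwahori invariants inside a Borel subrepresentation \cite[\S4]{Pas07}, which was developed further by Hu \cite{Hu12}. The way we localise on $\PP(K)$ is modelled on Colmez's sheaves for $K=\Q_p$ \cite{Col10}. We make no assumption on the length of the reductions.

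On the global side, the idea of viewing a $p$-adic $L$-function as a functional on completed cohomology is due to Breuil and Emerton over $\Q$ \cite{Bre10,Eme05}. When $F$ has infinitely many units, the automorphic cycles do not lift to infinite level at $p$. We remove the units with auxiliary primes, as in Chevalley's theorem \cite{Che51} and the Taylor--Wiles method. Related families of tame twists occur in the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}.

Our results have two limits. They say nothing at critical slope. They also do not show that the $p$-adic $L$-function is non-zero in parallel weight two, which remains open over a general number field.

\subsection*{Structure of the paper}

Section \ref{sec:notation} fixes notation. We construct the Euler system in Section \ref{sec:euler} and prove that it is admissible in Section \ref{sec:adm}. Sections \ref{sec:recurrent} and \ref{sec:density} contain the local theory, and Section \ref{sec:primes} provides the auxiliary primes. The uniqueness theorem is proved in Section \ref{sec:main}, and Section \ref{sec:remarks} comments on its hypotheses.

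\section{Notation and overconvergent modular symbols}\label{sec:notation}

\subsection{Notation}

Let $F$ have $r_1$ real and $r_2$ complex places, and put $q=r_1+r_2$. Let $\OO_p=\OO_F\otimes\Z_p$, and fix a uniformiser $\varpi_v$ at each finite place $v$. For an ideal $\mathfrak c$, let $\varpi_{\mathfrak c}$ be the corresponding product of uniformisers. Let $E(\mathfrak c)$ be the group of totally positive units congruent to $1$ modulo $\mathfrak c$, and put $e(\mathfrak c)=[E(1):E(\mathfrak c)]$. Write $\Cl(\mathfrak c)$ for the narrow ray class group. Let $F_\infty^+$ be the identity component of $(F\otimes\mathbb R)^\times$, with maximal compact subgroup $F_\infty^1$, and fix an orientation of $F_\infty^+/F_\infty^1\cong\mathbb R^q$.

Our coefficient field is a sufficiently large finite extension $L/\Q_p$. All our constructions commute with finite extension of $L$, and we enlarge it freely. Let $\Sigma$ be the set of embeddings $F\to L$, and write $z^{\mathbf r}=\prod_\sigma\sigma(z)^{r_\sigma}$ for $z\in F_p$. Put
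\[
a(y)=\sm{y}{0}{0}{1},\qquad n(b)=\sm1b01,\qquad \bar n(c)=\sm10c1 .
\]
Let $P$ be the group of matrices $n(b)a(y)$. Matrices act on $\PP$ by M\"obius transformations.

Fix a weight $\lambda=(\kk,\vv)$ as in \cite{BW}; in particular $\kk\ge0$ and $\kk+2\vv$ is parallel. Let $V_\lambda$ be the span of the functions $z^{\ii}$ with $0\le\ii\le\kk$. The group $\GL(F_p)$ acts on it by
\begin{equation}\label{eq:action}
\sm abcd f(z)=(ad-bc)^{\vv}(a-cz)^{\kk}f\Big(\frac{dz-b}{a-cz}\Big).
\end{equation}
This is the action of \cite[\S6]{BW}, with $z$ replaced by $-z$.

We write $\cA(X)$ for the space of locally $\Q_p$-analytic functions $X\to L$, and $\cA_c(X)$ for those with compact support, with their usual topologies. A distribution on a compact abelian $p$-adic Lie group is determined by its values at continuous characters, and these values form a rigid analytic function of the character. This is Amice's theorem (see \cite{ST01}).

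\subsection{Modular symbols}

Let $\n$ be an ideal divisible by $p$, and let $Y=Y_1(\n)$ be the locally symmetric space of level $\Omega_1(\n)$, as in \cite[\S1.1]{BW}. This group acts on $\cA(\OO_p)$ through its component at $p$, by (\ref{eq:action}). Let $\cD_\lambda$ be the dual of $\cA(\OO_p)$. A local section of the associated sheaf on $Y$ is a function $s(g)\in\cD_\lambda$ satisfying $s(\gamma gk)(f)=s(g)(k_pf)$ for $\gamma\in\GL(F)$ and $k\in\Omega_1(\n)$. We normalise the Hecke operators at $\qq\nmid\n$ and $\pp\mid p$ by
\begin{align*}
(S_\qq s)(g)&=s(g\varpi_\qq),\qquad
(T_\qq s)(g)=\sum_{b\bmod\qq}s\big(gn(b)a(\varpi_\qq)\big)+s\big(g\varpi_\qq a(\varpi_\qq)^{-1}\big),\\
(U_\pp s)(g)(f)&=\sum_{b\bmod\pp}s\big(gn(b)a(\varpi_\pp)\big)\big(f(b+\varpi_\pp z)\big).
\end{align*}

Fix a cuspidal eigenform $\Phi$ of weight $\lambda$ and level $\Omega_1(\n)$. Let $\theta\in\hc(Y,V_\lambda^*)$ be its $p$-adic modular symbol, normalised by a choice of periods \cite[\S3]{BW}. Write $\omega_\qq$, $\lambda_\qq$ and $\alpha_\pp$ for the eigenvalues of $S_\qq$, $T_\qq$ and $U_\pp$ on $\theta$. They lie in $\OO_L$, as the operators preserve integral cohomology. We assume throughout that $\Phi$ has \emph{small slope}. Our $U_\pp$ omits the factor $\varpi_\pp^{\vv}$ present in \cite{BW}, so this condition reads
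\begin{equation}\label{eq:small}
|\alpha_\pp|>|\varpi_\pp|^{k_\pp^0+1}\qquad\text{for all }\pp\mid p,
\end{equation}
where $k_\pp^0$ is the least $k_\sigma$ with $\sigma$ inducing $\pp$. By the control theorem \cite[\S8]{BW}, there is a unique eigensymbol $\Psi\in\hc(Y,\cD_\lambda)$ with the same eigenvalues that specialises to $\theta$.

For an open subgroup $\Omega_p$ of the $p$-component of $\Omega_1(\n)$, let $Y(\Omega_p)$ be the corresponding cover of $Y$. The group $\GL(F_p)$ acts smoothly on $\varinjlim\hc(Y(\Omega_p),V_\lambda^*)$, and we let $\pi$ be the subrepresentation generated by $\theta$. Let $\pi_\pp\subset\pi$ be the $\GL(F_\pp)$-span of $\theta$. After extension of scalars, it is a finite sum of copies of the local component at $\pp$ of the automorphic representation attached to $\Phi$. In particular, it has finite length and a central character.

\section{Construction of the Euler system}\label{sec:euler}

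\subsection{Evaluation maps}

Let $g\in\GL(\A_F^f)$ and $f\in\cA(\OO_p)$. Suppose that there is a torsion-free subgroup $E\subset E(1)$ of finite index such that $g^{-1}a(E)g$ lies in $\Omega_1(\n)$ and fixes $f$. We then have a proper map
\[
c_g:E\backslash F_\infty^+/F_\infty^1\longrightarrow Y,\qquad x\longmapsto a(x)g,
\]
and evaluation at $f$ maps $c_g^*\cD_\lambda$ to the constant sheaf $L$.

\begin{defn}
Let $\Ev(g;f)\in L$ be the integral of the resulting class $(c_g^*\Psi)(f)$, divided by $[E(1):E]$. It does not depend on $E$.
\end{defn}

\begin{lem}\label{lem:ev}
Suppose that $\Ev(g;f)$ is defined. Then:
\begin{itemize}
\item[(i)] $\Ev(a(\gamma)gk;k_p^{-1}f)=\Ev(g;f)$ for totally positive $\gamma\in F^\times$ and $k\in\Omega_1(\n)$;
\item[(ii)] $\lambda_\qq\Ev(g;f)=\sum_{b\bmod\qq}\Ev(gn(b)a(\varpi_\qq);f)+\omega_\qq\Ev(ga(\varpi_\qq)^{-1};f)$ for $\qq\nmid\n$;
\item[(iii)] $\alpha_\pp\Ev(g;f)=\sum_{b\bmod\pp}\Ev(gn(b)a(\varpi_\pp);f(b+\varpi_\pp z))$ for $\pp\mid p$.
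\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from the transformation law for sections, as $\gamma$ only translates the cycle. For (ii) and (iii), shrink $E$ until the Hecke correspondence splits completely over the cycle, and use that $\Psi$ is an eigensymbol.
\end{proof}

\subsection{The distributions $\mu_\m$}

Let $\cM$ be the set of squarefree ideals prime to $\n$. For $\m\in\cM$, put $\cG_\m=\Cl(\m p^\infty)$. This is a compact $p$-adic Lie group, with an exact sequence
\begin{equation}\label{eq:ray}
1\longrightarrow\OO_p^\times/\overline{E(\m)}\longrightarrow\cG_\m\longrightarrow\Cl(\m)\longrightarrow1 .
\end{equation}
For an ideal $\mathfrak c$, let $n_{\mathfrak c}\in\GL(\A_F^f)$ equal $n(\varpi_{\mathfrak c}^{-1})$ at the places dividing $\mathfrak c$, and $1$ elsewhere. Let $\delta$ be the character of $F_p^\times$ given by
\[
\delta(u)=u^{\kk+\vv}\quad(u\in\OO_p^\times),\qquad\delta(\varpi_\pp)=\alpha_\pp .
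\]

\begin{defn}
For $\varphi\in\cA(\cG_\m)$ and a finite idele $y$, let $\varphi_y\in\cA(\OO_p)$ equal $\delta(z)\varphi(yz)$ on $\OO_p^\times$ and zero elsewhere. Define a distribution on $\cG_\m$ by
\[
\mu_\m(\varphi)=e(\m)\sum_{y\in\Cl(\m)}\Ev\big(a(y)n_\m;\varphi_y\big).
\]
\end{defn}

We have $a(u)\varphi_{yu}=\varphi_y$ for $u\in\OO_p^\times$. Hence $\varphi_y$ is fixed by $a(E(\m))$, and by Lemma \ref{lem:ev}(i) each term depends only on the class of $y$.

\begin{lem}\label{lem:unfold}
Let $\ff\mid p^\infty$ be divisible by every prime above $p$. Then
\[
\mu_\m(\varphi)=\frac{e(\m\ff)}{\delta(\varpi_\ff)}\sum_{y\in\Cl(\m\ff)}\Ev\big(a(y\varpi_\ff)n_{\m\ff};\,\varphi_y(1+\varpi_\ff z)\big).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:ev}(iii) repeatedly. Only units $b$ modulo $\ff$ contribute. For these we use Lemma \ref{lem:ev}(i) and the identity
\begin{equation}\label{eq:matrix}
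n(b)a(\varpi)=a(\varpi b)\,n(\varpi^{-1})\,a(b^{-1}),
\end{equation}
noting that $a(b^{-1})$ sends $\varphi_y(b+\varpi_\ff z)$ to $\varphi_{yb}(1+\varpi_\ff z)$. The products $yb$ represent each class of $\Cl(\m\ff)$ exactly $e(\m\ff)/e(\m)$ times.
\end{proof}

\begin{rem}\label{rem:compare}
The matrices $a(y)n_{\mathfrak c}$ define the automorphic cycles of \cite[\S4]{BW}. For $\m=1$ and fixed $\ff$, the formula above is the definition of the $p$-adic $L$-function in \cite[\S9]{BW}, up to the change of variable $x\mapsto(\varpi_\ff x)^{-1}$ on $\cG_1$ and a constant coming from the normalisation of $U_\pp$. We therefore call $\mu_1$ the $p$-adic $L$-function of $\Phi$.
\end{rem}

\subsection{Compatibility over the choice of $\m$}

For $\qq\nmid\n$, put $Q_\qq(X)=-(1-\lambda_\qq X+\omega_\qq X^2)$.

\begin{defn}\label{def:euler}
An \emph{Euler system of distributions} is a collection $(\nu_\m)_{\m\in\cM}$, with $\nu_\m$ a distribution on $\cG_\m$, such that
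\[
\nu_{\m\qq}(\chi)=Q_\qq(\chi(\qq))\,\nu_\m(\chi)
\]
for every prime $\qq\nmid\m\n$ and every continuous character $\chi$ of $\cG_\m$.
\end{defn}

\begin{prop}\label{prop:euler}
The collection $(\mu_\m)$ is an Euler system of distributions.
\end{prop}

\begin{proof}
We have $\chi_y=\chi(y)\chi_1$. Take $g=a(y)n_\m$ and $f=\chi_1$ in Lemma \ref{lem:ev}(ii), multiply by $e(\m)\chi(y)$, and sum over $y\in\Cl(\m)$. The term $b=0$ gives $\chi(\qq)^{-1}\mu_\m(\chi)$. By (\ref{eq:matrix}), the terms $b\ne0$ give $\chi(\qq)^{-1}\mu_{\m\qq}(\chi)$. Thus
\[
\lambda_\qq\mu_\m(\chi)=\chi(\qq)^{-1}\big(\mu_\m(\chi)+\mu_{\m\qq}(\chi)\big)+\omega_\qq\chi(\qq)\mu_\m(\chi).\qedhere
\]
\end{proof}

\subsection{Interpolation of $L$-values}\label{sec:interp}

\begin{defn}
Let $0\le\jj\le\kk$. A character $\chi$ of $\cG_\m$ is \emph{critical of type $\jj$} if $\chi(z)=z^{-\jj-\vv}$ for all $z\in\OO_p^\times$ close to $1$. We call $\jj$ a \emph{critical type} if such a character exists for some $\m\in\cM$.
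\end{defn}

These characters are the inverses of the $p$-adic avatars of Hecke characters of infinity type $\jj+\vv$. There is always a critical type. Indeed, if $j_\sigma=\lfloor k_\sigma/2\rfloor$, then $\jj+\vv$ is parallel, and a power of the cyclotomic character has type $\jj$. When the $k_\sigma$ are even, this is the central point.

If $\chi$ is critical of type $\jj$ and its conductor divides $\m\ff$, then Lemma \ref{lem:unfold} gives
\begin{equation}\label{eq:interp}
\mu_\m(\chi)=\frac{e(\m\ff)}{\delta\chi(\varpi_\ff)}\sum_{y\in\Cl(\m\ff)}\chi(y)\,\Ev\big(a(y)n_{\m\ff};\,(1+\varpi_\ff z)^{\kk-\jj}\big).
\end{equation}
The test function lies in $V_\lambda$, so the right side involves only the classical symbol $\theta$. It is the sum computed in \cite[\S\S4.3, 5, 10.1]{BW}, where the integral formula allows any conductor. When the prime-to-$p$ conductor of $\chi$ is $\m$, it is the corresponding twisted $L$-value of $\Phi$, divided by a period and multiplied by a Gauss sum and explicit local factors. The values at the remaining critical characters follow from Proposition \ref{prop:euler}. The precise factors play no role below.

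\section{Admissibility}\label{sec:adm}

\subsection{Definitions}

A \emph{unitary Banach representation} of a $p$-adic Lie group is a continuous representation on an $L$-Banach space $\cB$ with an invariant norm. Write $\cB^\circ$ for the unit ball. The representation is \emph{admissible} if $\cB^\circ/p$ has only finitely many vectors fixed by each open subgroup \cite{ST02}. The same then holds for every $\cB^\circ/p^r$.

Let $P(F_p)$ act on $\cA_c(F_p)$ by
\[
\big(n(b)a(y)f\big)(z)=\delta(y)\,f\big((z-b)/y\big).
\]
For $P(\OO_p)$ acting on $\cA(\OO_p)$, this agrees with (\ref{eq:action}).

\begin{defn}\label{def:seminorm}
A seminorm on $\cA_c(F_p)$ is \emph{admissible} if it has the form $\|f\|=\|\iota(f)\|_{\cB}$, where:
\begin{itemize}
\item[(i)] $\cB$ is an admissible unitary Banach representation of $\GL(F_p)$;
\item[(ii)] $\iota:\cA_c(F_p)\to\cB$ is continuous, linear and $P(F_p)$-equivariant;
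\item[(iii)] there is a $\GL(F_p)$-equivariant linear map $\beta:\pi\otimes V_\lambda\to\cB$ such that $\iota(f\one_{\OO_p})=\beta(\theta\otimes f)$ for all $f\in V_\lambda$.
\end{itemize}
\end{defn}

The maximum of two admissible seminorms is admissible, as one sees by taking a direct sum.

Call $\phi\in\cA_c(F_p^\times)$ a \emph{test function} if it is invariant under a subgroup of finite index in $E(1)$. By continuity, it is then invariant under $E(\m)$ whenever $E(\m)$ lies in a small enough neighbourhood of $1$ in $\OO_p^\times$. For such $\m$, and for $y\in\cG_\m$, define $[y,\phi]\in\cA(\cG_\m)$ by
\[
[y,\phi](x)=\sum_{\substack{z\in F_p^\times/\overline{E(\m)}\\ yz=x}}\phi(z).
\]
The sum is finite by (\ref{eq:ray}). If $\phi$ is supported on $\OO_p^\times$, then $[y,\phi]$ is a copy of $\phi$ on the coset of $y$.

\begin{defn}\label{def:admissible}
An Euler system $(\nu_\m)$ is \emph{admissible} if there is an admissible seminorm with the following property. For each test function $\phi$ and each $\varepsilon>0$, there is a neighbourhood $U$ of $1$ in $\OO_p^\times$ such that
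\[
\big|\nu_\m([y,\phi])\big|\le\max\big(\|\delta\phi\|,\varepsilon\big)
\]
for all $\m\in\cM$ with $E(\m)\subset U$ and all $y\in\cG_\m$.
\end{defn}

Admissible Euler systems form a vector space.

\subsection{Completed cohomology}

Put
\[
\tH^\circ=\varprojlim_r\varinjlim_{\Omega_p}\hc\big(Y(\Omega_p),\OO_L/p^r\big),\qquad\tH=\tH^\circ[1/p].
\]
Give $\tH$ the $|L|$-valued norm whose unit ball is the image of $\tH^\circ$. By Emerton's theorem \cite[\S\S2.1--2.2]{Eme06}, $\tH$ is an admissible unitary Banach representation of $\GL(F_p)$, which acts by right translation.

Let $\cA_s^\circ\subset\cA(\OO_p)$ consist of the functions given on each coset $b+p^s\OO_p$ by an integral restricted power series in the variables $\sigma((z-b)/p^s)$. Let $\cD_s^\circ$ be its $\OO_L$-dual. The image of $\Psi$ in
\[
\hc(Y,\cD_s^\circ[1/p])=\hc(Y,\cD_s^\circ)[1/p]
\]
has the form $p^{-c}\Psi_s$, with $\Psi_s$ integral. If $f\in\cA_s^\circ$, then $f$ is fixed modulo $p^r$ by some $\Omega_p$. Evaluating $\Psi_s$ at $f$ therefore gives a class in $\hc(Y(\Omega_p),\OO_L/p^r)$. As $r$ varies, these classes define $\Psi_s(f)\in\tH^\circ$. We put
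\[
\iota(f)=p^{-c}\Psi_s(f)\in\tH .
\]
This does not depend on the choices, and it defines a continuous linear map on $\cA(\OO_p)$.

\begin{prop}\label{prop:iota}
The map $\iota$ extends to $\cA_c(F_p)$, and the extension defines an admissible seminorm.
\end{prop}

\begin{proof}
The transformation law for sections shows that $\iota$ commutes with $P(\OO_p)$. The relation $U_\pp\Psi=\alpha_\pp\Psi$ gives
\[
\alpha_\pp\,\iota(f)=\sum_{b\bmod\pp}n(b)a(\varpi_\pp)\,\iota\big(f(b+\varpi_\pp z)\big).
\]
For $f$ supported on $\varpi_\pp\OO_p$, this says that $\iota$ commutes with $a(\varpi_\pp)$. Since $\cA_c(F_p)=\bigcup_m a(p)^{-m}\cA(\OO_p)$, there is a unique $P(F_p)$-equivariant extension, and it is continuous.

The same construction with coefficients in $V_\lambda^*$ gives a $\GL(F_p)$-equivariant map $\beta:\pi\otimes V_\lambda\to\tH$. Condition (iii) of Definition \ref{def:seminorm} holds because $\Psi$ specialises to $\theta$.
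\end{proof}

\begin{thm}\label{thm:adm}
The Euler system $(\mu_\m)$ is admissible.
\end{thm}

\begin{proof}
We use the seminorm of Proposition \ref{prop:iota}. Write a test function as a finite sum $\phi(z)=\sum_i\phi_i(z/\xi_i)$, where $\xi_i\in F_p^\times$ and each $\phi_i$ is a test function supported on $\OO_p^\times$. Put $f_i=\delta\phi_i$. Then $\delta\phi=\sum_ia(\xi_i)f_i$ and $[y,\phi]=\sum_i[y\xi_i,\phi_i]$. Lifting $y$ to an idele, we get
\begin{equation}\label{eq:period}
\mu_\m([y,\phi])=e(\m)\sum_i\Ev\big(a(y)n_\m a(\xi_i);f_i\big).
\end{equation}

After scaling $\phi$, we may assume that all $f_i$ lie in some $\cA_s^\circ$. Put $\kappa=\sum_ia(\xi_i)\Psi_s(f_i)\in\tH^\circ$, so that $\iota(\delta\phi)=p^{-c}\kappa$. Choose $\gamma\in\OO_L$ with $|\gamma|=\|\kappa\|$. Then $\kappa-\gamma\kappa'$ is torsion for some $\kappa'\in\tH^\circ$. Multiplying $\Psi_s$ by a power of $p$, and adjusting $c$ and $\gamma$, we may assume that $\kappa=\gamma\kappa'$.

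Fix $r$. Choose $\Omega_p$ so small that the following hold modulo $p^r$: each $f_i$ is fixed by $a(\xi_i)^{-1}\Omega_pa(\xi_i)$, all the classes above are defined on $Y(\Omega_p)$, and $\kappa=\gamma\kappa'$ there. Let $U$ be a torsion-free open subgroup of $\OO_p^\times$ with $a(U)\subset\Omega_p$, such that $E(1)\cap U$ fixes $\phi$.

Suppose that $E(\m)\subset U$. The $p$-component of $a(y)n_\m$ is diagonal, so for every $y$ the cycle $x\mapsto a(xy)n_\m$ lifts to a proper map
\[
E(\m)\backslash F_\infty^+/F_\infty^1\longrightarrow Y(\Omega_p).
\]
By (\ref{eq:period}), the number $p^c\mu_\m([y,\phi])$ lies in $\OO_L$, and modulo $p^r$ it is the integral of $\kappa$ over this cycle. It therefore lies in the ideal $(\gamma,p^r)$. Hence
\[
|\mu_\m([y,\phi])|\le\max\big(\|\delta\phi\|,|p|^{r-c}\big).
\]
As $c$ does not depend on $r$, this proves the theorem.
\end{proof}

\section{Recurrent sets}\label{sec:recurrent}

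This section is purely local. Let $K/\Q_p$ be finite, with ring of integers $\oo$ and uniformiser $\varpi$. Put $G=\GL(K)$, $P=P(K)$ and $t=a(\varpi)$. Let $N$ and $\overline N$ be the upper and lower unipotent subgroups, and let $N_0=n(\oo)$. For $s\ge1$, put
\[
P_s=\{n(b)a(y)\in P:b\in\oo,\ y\in\varpi^s\oo\},
\]
so that $P_sP_{s'}\subset P_{s+s'}$. Angle brackets denote $\OO_L$-spans.

Let $A$ be a smooth representation of $G$ on an $\OO_L/p^r$-module, with a central character. We assume that $A$ is \emph{locally admissible}, that is, a union of admissible subrepresentations. This property passes to subquotients, since the Iwasawa algebra of a compact $p$-adic Lie group is Noetherian. Fix a $P$-stable submodule $C\subset A$.

\subsection{Localisation on the projective line}

\begin{defn}
A finite set $X\subset C$ is \emph{recurrent} if $X\subset\langle P_1X\rangle$. For an open set $O\subset\PP(K)$, let $\cR(O)\subset A$ be the span of all $gX$, where $X$ is recurrent and $g\in G$ satisfies $g\oo\subset O$.
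\end{defn}

Finite unions of recurrent sets are recurrent, and $g\cR(O)=\cR(gO)$. If $X$ is recurrent, then by iteration
\begin{equation}\label{eq:refine}
gX\subset\langle ghX:h\in P_s\rangle\qquad\text{for all }g\in G\text{ and }s\ge1 .
\end{equation}

\begin{lem}\label{lem:local}
\leavevmode
\begin{itemize}
\item[(i)] We have $\cR(\bigcup_iO_i)=\sum_i\cR(O_i)$ for any family of open sets $O_i$.
\item[(ii)] If $O\subset K$, then $\cR(O)$ is spanned by the sets $gX$ with $X$ recurrent, $g\in P$ and $g\oo\subset O$.
\item[(iii)] If $u\in G$ is unipotent, fixes a point $x$ and preserves $O$, then $(u-1)\cR(O)\subset\cR(O\setminus\{x\})$.
\end{itemize}
\end{lem}

\begin{proof}
In each case we start with a generating set $gX$ and apply (\ref{eq:refine}) with $s$ large. Write $h=n(b)a(y)\in P_s$.

(i) By compactness of $\oo$, if $s$ is large then each $gh\oo$ lies in one of the $O_i$.

(ii) Let $(c,d)$ be the bottom row of $g$. Since $\infty\notin g\oo$, we have $|c|<|d|$. The bottom row of $gh$ is $(cy,cb+d)$, so $gh=g'\bar n(c')$ with $g'$ upper triangular and $c'=cy/(cb+d)\in\varpi^s\oo$. For large $s$, the element $\bar n(c')$ fixes the finite set $X$ pointwise, and it preserves $\oo$. Thus $ghX=g'X$ and $g'\oo\subset O$. As the centre acts by scalars, we may take $g'\in P$.

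(iii) If $x\notin gh\oo$, then both $ghX$ and $ughX$ lie in $\cR(O\setminus\{x\})$. Suppose that $x\in gh\oo$. Put $x_0=g^{-1}x$ and $x_1=h^{-1}x_0$; both lie in $\oo$. Then $g^{-1}ug=n(x_0)\bar n(c)n(-x_0)$ for some $c\in K$ not depending on $h$, and $h=n(x_0)a(y)n(-x_1)$. Hence
\[
(gh)^{-1}u(gh)=n(x_1)\,\bar n(cy)\,n(-x_1).
\]
This tends to $1$ as $s\to\infty$, uniformly in $h$. So for large $s$, the operator $u-1$ kills $ghX$.
\end{proof}

\subsection{Existence of recurrent sets}

Local admissibility is used only in the next result.

\begin{prop}\label{prop:recurrent}
For every $b\in K$, we have $(n(b)-1)\langle GC\rangle\subset\cR(K)$.
\end{prop}

\begin{proof}
Put $\cR=\cR(K)$, and define
\[
A'=\{x\in A:(n(b)-1)gx\in\cR\text{ for all }g\in G,\ b\in K\}.
\]
This is a subrepresentation of $A$. It contains $\cR$, by Lemma \ref{lem:local}(iii) with $O=\PP(K)$, and $N$ acts trivially on $A'/\cR$. We must show that $C\subset A'$.

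\emph{Step 1: $A/A'$ has no non-zero $N$-invariant vector.} Suppose that the image of $x\in A$ is $N$-invariant. Its stabiliser is open, so it contains some $\bar n(c)$ with $c\ne0$. It therefore contains $\mathrm{SL}_2(K)$. Hence $(n(b)-1)gx\in A'$ for all $g$ and $b$. For fixed $g$, the map $b\mapsto(n(b)-1)gx$ is then a homomorphism $K\to A'/\cR$. Its source is $p$-divisible and its target is killed by $p^r$, so it is zero. Thus $x\in A'$.

\emph{Step 2: a periodic vector.} Suppose that the image $\overline C$ of $C$ in $A/A'$ contains a vector $x\ne0$. Let $J=N_0T_1\overline N_1$ be the pro-$p$ Iwahori subgroup, where $T_1$ is its diagonal part and $\overline N_1=\bar n(\varpi\oo)$. Let $Z$ be the set of non-zero $J$-invariant vectors in $\overline C\cap\langle Gx\rangle$. It is finite, by local admissibility.

For large $s$, the vector $t^sx$ is fixed by $\overline N_1$, so its $J$-span lies in $\overline C$. A pro-$p$ group acting smoothly on a non-zero $p$-power torsion module has a non-zero invariant vector. Hence $Z$ is non-empty.

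Let $\mathfrak a$ be the augmentation ideal of $\OO_L[N_0]$, and let $v\in Z$. By Step 1, there is an $s\ge1$ such that $t^sv$ is not fixed by $N_0$. It is fixed by $T_1\overline N_1$. Therefore
\[
\mathfrak a\,t^sv=\langle(j-1)t^sv:j\in J\rangle
\]
is non-zero and $J$-stable, and so it contains an element of $Z$. Choosing one for each $v$ gives a map $Z\to Z$, which has a periodic point. Since $\mathfrak at^s\mathfrak at^{s'}\subset\mathfrak at^{s+s'}$, we obtain $v\in Z$ and $S\in\mathfrak at^s$, with $s\ge1$, such that $Sv=v$.

\emph{Step 3: lifting.} Lift $v$ to $\tilde v\in C$, and put $w=S\tilde v$. This is another lift of $v$ to $C$. As $\tilde v-S\tilde v\in A'$ and $S\in\mathfrak at^s$, we have
\[
w-Sw=S(\tilde v-S\tilde v)\in\cR .
\]
By Lemma \ref{lem:local}(ii), $w-Sw$ lies in the span of $g_1X,\dots,g_lX$ for a recurrent set $X$ and elements $g_i\in P$. Choose $m\ge0$ such that $t^mg_i\in P_1$ for all $i$. The operator $t^mSt^{-m}$ is a linear combination of elements of $P_1$, and
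\[
t^mw=(t^mSt^{-m})\,t^mw+t^m(w-Sw).
\]
Hence $X\cup\{t^mw\}$ is recurrent. It follows that $w\in\cR\subset A'$, which contradicts $v\ne0$.
\end{proof}

\section{A density theorem}\label{sec:density}

\subsection{Functionals supported at two points}

Keep the local notation. Call a unitary Banach representation $\cB$ of $G$ \emph{locally admissible} if each $\cB^\circ/p^r$ is. Let $T'$ be the diagonal torus of $\mathrm{SL}_2(K)$. The group $G$ acts on functionals by $(g\ell)(x)=\ell(g^{-1}x)$.

\begin{prop}\label{prop:two}
Let $\cB$ be a locally admissible unitary Banach representation of $G$ with a central character, and let $W\subset\cB$ be a $P$-stable subspace. Let $\ell$ be a continuous functional on $\cB$ such that, for each $w\in W$,
\begin{equation}\label{eq:decay}
\ell\big(n(b)a(y)w\big)\longrightarrow0\qquad\text{as }y/b\to0\quad(b,y\in K^\times).
\end{equation}
Then for every $\tau\in T'$, the restriction of $\ell-\tau\ell$ to the $G$-span of $W$ is the sum of an $N$-invariant functional and an $\overline N$-invariant functional.
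\end{prop}

\begin{proof}
We may assume that $\ell(\cB^\circ)\subset\OO_L$. For $\tau=\mathrm{diag}(x,x^{-1})$, we have
\[
\tau=n(x-x^2)\,\bar n(-x^{-1})\,n(x-1)\,\bar n(1).
\]
Let $g_i$ be the product of the first $i$ factors, and put
\[
\ell'=\ell-g_1\ell+g_2\ell-g_3\ell,\qquad\ell''=g_1\ell-g_2\ell+g_3\ell-\tau\ell .
\]
Then $\ell-\tau\ell=\ell'+\ell''$. We claim that on the $G$-span of $W$, the functional $\ell'$ is $\overline N$-invariant and $\ell''$ is $N$-invariant. It is enough to prove this modulo $p^r$ for every $r$. Let $A=\cB^\circ/p^r$, let $C$ be the image of $W\cap\cB^\circ$, and view the functionals as linear maps $A\to\OO_L/p^r$.

Say that such a map \emph{vanishes near} $z\in\PP(K)$ if it kills $\cR(O)$ for some neighbourhood $O$ of $z$. Its \emph{germ} at $z$ is its class modulo the maps that vanish near $z$. An element $g\in G$ carries germs at $z$ to germs at $gz$. By Lemma \ref{lem:local}(i), a map that vanishes near every point of an open set $O$ kills $\cR(O)$.

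The map $\ell$ kills $\cR(K^\times)$. Indeed, by Lemma \ref{lem:local}(ii) we need only consider $gX$ with $X$ recurrent, $g\in P$ and $0\notin g\oo$. For $h\in P_s$ we have $gh=n(b)a(y)$ with $|y/b|\le|\varpi|^s$. So $\ell(ghX)=0$ for large $s$ by (\ref{eq:decay}), and $\ell(gX)=0$ by (\ref{eq:refine}).

Thus $\ell$ has at most two non-zero germs, say $m_0$ at $0$ and $m_\infty$ at $\infty$. Each $n(b)$ preserves all sufficiently small discs around $\infty$. Hence $N$ fixes $m_\infty$, by Lemma \ref{lem:local}(iii). In the same way, $\overline N$ fixes $m_0$. It follows that
\[
g_1m_\infty=m_\infty,\qquad g_2m_0=g_1m_0,\qquad g_3m_\infty=g_2m_\infty,\qquad\tau m_0=g_3m_0 .
\]
In the direct sum of the modules of germs at all points, the image of $\ell'$ is therefore $m_0-\tau m_0$, and the image of $\ell''$ is $m_\infty-\tau m_\infty$. So $\ell''$ vanishes near every point of $K$, and it kills $\cR(K)$. By Proposition \ref{prop:recurrent}, it is $N$-invariant on $\langle GC\rangle$. The same argument applies to the translate of $\ell'$ by $\sm0110$, and shows that $\ell'$ is $\overline N$-invariant on $\langle GC\rangle$.
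\end{proof}

\subsection{Weight spaces}

Let $V$ be an irreducible algebraic representation of $\mathrm{Res}_{K/\Q_p}\GL$, realised on polynomials as in (\ref{eq:action}). Its weight vectors are the multiples of the monomials $z^{\ii}$. If $\varrho$ is a smooth representation of $G$ of finite length, then $\varrho\otimes V$ has finite-dimensional $N$-coinvariants. This is because $\varrho$ does, and $N$ acts unipotently on $V$. The same holds for $\overline N$.

\begin{thm}\label{thm:weight}
Let $\varrho$ be an absolutely irreducible smooth representation of $G$. Let $\cB$ be an admissible unitary Banach representation of $G$ containing $\varrho\otimes V$ as a dense subrepresentation. Then for each weight vector $z^{\ii}\in V$, the closure of $\varrho\otimes z^{\ii}$ has finite codimension in $\cB$.
\end{thm}

\begin{proof}
Let $\ell$ be a continuous functional that kills $\varrho\otimes z^{\ii}$. For $x\in\varrho$ and $h=n(b)a(y)$ with $b\ne0$, we have
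\[
h\big(x\otimes(1+yz/b)^{\ii}\big)\in\varrho\otimes z^{\ii}.
\]
As $h$ is an isometry, this gives
\begin{equation}\label{eq:approx}
\big|\ell(h(x\otimes1))\big|\le\|\ell\|\cdot\big\|x\otimes\big(1-(1+yz/b)^{\ii}\big)\big\|,
\end{equation}
and the right side tends to $0$ with $y/b$. Proposition \ref{prop:two} therefore applies to $W=\varrho\otimes1$. The $G$-span of $W$ is $\varrho\otimes V$, because $V$ is irreducible under every open subgroup of $G$. Hence each $\ell-\tau\ell$ lies in a finite-dimensional space of functionals on $\varrho\otimes V$ that does not depend on $\ell$ or $\tau$.

The group $T'$ is topologically finitely generated. The $T'$-invariant functionals on $\varrho\otimes V$ form a finite-dimensional space, by the theory of the Kirillov model. So the space of all such $\ell$ is finite-dimensional, and we conclude by the Hahn--Banach theorem.
\end{proof}

\subsection{The density theorem}

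We return to the number field $F$. Call a function on $F_\pp$ \emph{locally polynomial} if it is locally in the factor $V_\pp$ of $V_\lambda=\bigotimes_\pp V_\pp$.

\begin{thm}\label{thm:density}
Fix an admissible seminorm and $0\le\ii\le\kk$. Let $f=\prod_\pp f_\pp$, where $f_\pp\in\cA_c(F_\pp^\times)$. For every $\varepsilon>0$ there is a locally constant, compactly supported function $\psi$ on $F_p^\times$ such that $\|f-z^{\ii}\psi\|\le\varepsilon$.
\end{thm}

\begin{proof}
Let $(\cB,\iota,\beta)$ define the seminorm. We approximate one variable at a time. Fix $\pp$, put $K=F_\pp$, and fix a product $f'$ of functions of the other variables. The map $\iota_\pp(\phi)=\iota(\phi f')$ on $\cA_c(K)$ is continuous and $P$-equivariant.

\emph{Step 1: reduction to locally polynomial functions.} This is the usual Amice--V\'elu argument. For large $s$, divide a compact open subset of $K^\times$ containing the support of $f_\pp$ into discs $b+\varpi^s\oo$. On each disc, discard the terms $(z-b)^{\mathbf r}$ of the Taylor series of $f_\pp$ for which some $r_\sigma>k_\sigma$. This gives a locally polynomial function $f_s$, and
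\[
f_\pp-f_s=\alpha_\pp^{-s}\sum_bn(b)t^sR_b,
\]
where each $R_b$ is a power series on $\oo$ of Gauss norm $O(|\varpi|^{s(k_\pp^0+1)})$, uniformly in $b$. By (\ref{eq:small}), $\iota_\pp(f_\pp-f_s)\to0$. Doing this for each $\pp$ in turn, we may assume that all the $f_\pp$ are locally polynomial.

\emph{Step 2: setting up at one prime.} Now let $f'$ be locally polynomial, and write $\ii$ also for its part at $\pp$. By induction over the primes, it suffices to show that the closure of $\iota_\pp(z^{\ii}C_c^\infty(K^\times))$ contains $\iota_\pp(\cA_c(K^\times))$.

The function $f'$ is a finite sum of translates $h_l(f_l\one)$. Here $h_l$ lies in $P$ at the primes other than $\pp$, the $f_l$ lie in $\bigotimes_{\pp'\ne\pp}V_{\pp'}$, and $\one$ is the indicator function of the integers at those primes. The formula $\beta_\pp(x\otimes v)=\sum_lh_l\beta(x\otimes vf_l)$ defines a $G$-equivariant map $\pi_\pp\otimes V_\pp\to\cB$, and $\iota_\pp(v\one_\oo)=\beta_\pp(\theta\otimes v)$ for $v\in V_\pp$.

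Let $\cB_\pp$ be the closure of the image of $\beta_\pp$. It has a central character, and by the argument of Step 1 it contains the image of $\iota_\pp$. It is also locally admissible. Indeed, $\cB_\pp^\circ/p^r$ embeds in $\cB^\circ/p^r$. The latter is the union of its invariants under compact open subgroups of $\prod_{\pp'\ne\pp}\GL(F_{\pp'})$, and each of these is an admissible representation of $G$.

\emph{Step 3: applying Proposition \ref{prop:two}.} Let $\ell$ be a continuous functional on $\cB_\pp$ that kills $\iota_\pp(z^{\ii}C_c^\infty(K^\times))$, and put $W=\iota_\pp(C_c^\infty(K))$. For $\phi\in C_c^\infty(K)$ and $h=n(b)a(y)$ with $b\ne0$, we have
\[
h\big((1+yz/b)^{\ii}\phi\big)=(z/b)^{\ii}\cdot h\phi,
\]
and $h\phi$ is supported in $K^\times$ when $y/b$ is small. As in (\ref{eq:approx}), condition (\ref{eq:decay}) follows. The space $W$ is spanned by the $P$-translates of $\beta_\pp(\theta\otimes1)$, so its $G$-span is the image of $\beta_\pp$. This image is dense in $\cB_\pp$, and its coinvariants under $N$ and $\overline N$ are finite-dimensional. By Proposition \ref{prop:two}, the $T'$-translates of $\ell$ span a finite-dimensional space.

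Restrict $\ell\circ\iota_\pp$ to a coset of $\oo^\times$ in $K^\times$, and view it as a distribution $\nu$ on $\oo^\times$. The element $a(x^2)$ acts on $\cB_\pp$ as a scalar multiple of $\mathrm{diag}(x,x^{-1})$. Hence the translates of $\nu$ by squares span a finite-dimensional space. The squares have finite index, so $\nu$ is non-zero at only finitely many characters of $\oo^\times$. By Amice's theorem, $\nu=0$. Thus $\ell$ kills $\iota_\pp(\cA_c(K^\times))$, and the Hahn--Banach theorem completes the proof.
\end{proof}

\section{Auxiliary primes}\label{sec:primes}

Admissibility gives information only when $E(\m)$ is small. We now show how to shrink $E(\m)$ while keeping the Euler factors away from zero. Call $\m\in\cM$ \emph{deep} if $E(\m)$ is torsion-free and contained in $1+p\OO_p$.

\subsection{Kummer theory}

Let $l$ be a prime, and let $E\subset E(1)$ be torsion-free of finite index, so that $E$ has rank $q-1$. Let $\Delta_l$ be the absolute Galois group of $F(\mu_{l^\infty})$. Let $\kappa:\Delta_l\to\mathrm{Hom}(E,\Z_l(1))$ be the Kummer homomorphism. The following is standard, and goes back to \cite{Che51}.

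\begin{lem}\label{lem:kummer}
\leavevmode
\begin{itemize}
\item[(i)] The image of $\kappa$ is open.
\item[(ii)] Let $\sigma_1,\dots,\sigma_{q-1}\in\Delta_l$ have linearly independent images under $\kappa$. There is a constant $c$ with the following property. If $n\ge c$, and the primes $\qq_i\nmid l$ have Frobenius $\sigma_i$ in $F(\mu_{l^n},E^{1/l^n})$, then $E\cap E(\qq_1\cdots\qq_{q-1})\subset E^{l^{n-c}}$.
\item[(iii)] Every element of $\cM$ divides a deep one.
\end{itemize}
\end{lem}

\begin{proof}
(i) The Kummer map $E\otimes\Q_l\to\mathrm H^1(F,\Q_l(1))$ is injective. Restriction to $\Delta_l$ is also injective, because $\mathrm H^1(\mathrm{Gal}(F(\mu_{l^\infty})/F),\Q_l(1))=0$. So the closed subgroup $\kappa(\Delta_l)$ annihilates no non-zero element of $E\otimes\Q_l$, and it is open.

(ii) Let $\epsilon\in E$ be congruent to $1$ modulo $\qq_i$. As $\qq_i$ splits in $F(\mu_{l^n})$, the polynomial $X^{l^n}-\epsilon$ splits modulo $\qq_i$. Hence $\kappa(\sigma_i)(\epsilon)\equiv0\pmod{l^n}$. The claim follows, since the $\kappa(\sigma_i)$ span a subgroup of finite index.

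(iii) Adding one prime of large residue characteristic makes $E(\m)$ torsion-free. Now apply (ii) and the Chebotarev density theorem for each $l$ dividing the order of $(\OO_p/p)^\times$.
\end{proof}

\subsection{Bounding the Euler factors}

\begin{defn}
Let $\m$ be deep. A continuous character $\chi$ of $\cG_\m$ is \emph{good} if there are ideals $\mathfrak a_n$, with $\m\mathfrak a_n\in\cM$, such that:
\begin{itemize}
\item[(a)] every neighbourhood of $1$ in $\OO_p^\times$ contains $E(\m\mathfrak a_n)$ for all large $n$;
\item[(b)] the products $\prod_{\qq\mid\mathfrak a_n}Q_\qq(\chi(\qq))$ converge to a non-zero limit.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:good}
Let $\m$ be deep. A distribution on $\cG_\m$ that vanishes at all good characters is zero.
\end{prop}

\begin{proof}
If $q=1$, then $E(\m)$ is trivial and every character is good. Suppose that $q>1$, and take $l=p$ and $E=E(\m)$. View characters of $\cG_\m$ as Galois characters, with $\chi(\mathrm{Frob}_\qq)=\chi(\qq)$.

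Let $\sigma_1,\dots,\sigma_{q-1}\in\Delta_p$ have independent images under $\kappa$. By the Chebotarev density theorem, we can choose distinct primes $\qq_{i,n}\nmid\m\n$ whose Frobenius elements converge to $\sigma_i$ as $n\to\infty$. By Lemma \ref{lem:kummer}(ii), the ideals $\mathfrak a_n=\prod_i\qq_{i,n}$ satisfy (a), since $E\subset1+p\OO_p$. We choose the $\sigma_i$ in two different ways to obtain (b).

\emph{Case 1: $F$ has a complex place.} Then $F$ has at least two independent $\Z_p$-extensions. So there are a continuous homomorphism $\vartheta:\cG_\m\to\Z_p$ and an element $\sigma_0\in\Delta_p$ with $\vartheta(\sigma_0)\ne0$. Multiplying the $\sigma_i$ by $\sigma_0^{p^m}$ for a large $m$ preserves their independence, so we may assume that $\vartheta(\sigma_i)\ne0$ for all $i$.

The polynomials $Q_\qq$ have coefficients in the compact ring $\OO_L$. After passing to a subsequence, $Q_{\qq_{i,n}}$ therefore converges to a polynomial $Q_i$ with constant term $-1$. Every character $\chi$ with $\prod_iQ_i(\chi(\sigma_i))\ne0$ is good. Now let $\chi$ be arbitrary, and put $\chi_x=\chi\cdot(1+x)^{\vartheta}$ for $x\in2p\Z_p$. Each map $x\mapsto\chi_x(\sigma_i)$ is injective, so $\chi_x$ is good for all but finitely many $x$. By continuity in $x$, the distribution vanishes at $\chi$.

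\emph{Case 2: $F$ is totally real.} We show that every $\chi$ is good. By work of Carayol and Taylor (see \cite{Tay89}, and \cite{Tay95} for irreducibility), there is a continuous, absolutely irreducible two-dimensional $p$-adic Galois representation $\rho$ attached to $\Phi$. It is unramified at $\qq\nmid\n$, and $\rho(\mathrm{Frob}_\qq)$ has trace $\lambda_\qq$ and determinant $\omega_\qq\mathrm N\qq$. Put $\rho_\chi=\rho\otimes\chi$. Since $\sigma_i\in\Delta_p$, the norms $\mathrm N\qq_{i,n}$ tend to $1$ in $\Z_p$. Hence
\[
Q_{\qq_{i,n}}(\chi(\qq_{i,n}))\longrightarrow-\det\big(1-\rho_\chi(\sigma_i)\big).
\]

Suppose that $\det(1-\rho_\chi)$ vanishes on all of $\Delta_p$. Then $\mathrm{tr}\,\rho_\chi=1+\det\rho_\chi$ there. The restriction of $\rho_\chi$ to the normal subgroup $\Delta_p$ is semisimple, so it contains the trivial character. By irreducibility, $\Delta_p$ then acts trivially, and $\rho_\chi$ has abelian image. This is impossible.

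So $\det(1-\rho_\chi)$ is non-zero on some coset of an open subgroup of $\Delta_p$. By Lemma \ref{lem:kummer}(i), the image of this coset under $\kappa$ is open. We may therefore choose all the $\sigma_i$ in it, and (b) holds.
\end{proof}

Case 1 uses no Galois representation. The non-cyclotomic directions in the ray class group, which were the obstacle in \cite[\S12]{BW}, take its place.

\section{Main results}\label{sec:main}

Recall that $F$ is any number field, $p$ is any prime, and $\Phi$ is a small slope cuspidal eigenform over $F$ of level divisible by $p$.

\begin{thm}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] The collection $(\mu_\m)_{\m\in\cM}$ is an admissible Euler system of distributions. Its bottom layer $\mu_1$ is the $p$-adic $L$-function of $\Phi$. Its values at critical characters are the normalised critical $L$-values \textup{(\ref{eq:interp})}.
\item[(ii)] Let $\jj$ be a critical type. Let $(\mu'_\m)$ be an admissible Euler system of distributions such that $\mu'_\m(\chi)=\mu_\m(\chi)$ for every $\m\in\cM$ and every critical character $\chi$ of type $\jj$ whose prime-to-$p$ conductor is $\m$. Then $\mu'_\m=\mu_\m$ for all $\m$.
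\end{itemize}
\end{thm}

\begin{proof}
Part (i) combines Proposition \ref{prop:euler}, Theorem \ref{thm:adm}, Remark \ref{rem:compare} and Section \ref{sec:interp}.

For (ii), put $\nu_\m=\mu'_\m-\mu_\m$. This is an Euler system, and it is admissible for some seminorm $\|\cdot\|$. By the Euler relations, each $\nu_\m$ vanishes at every critical character of $\cG_\m$ of type $\jj$.

If $\nu_{\m\qq}=0$, then $\nu_\m=0$. Indeed, $\qq$ has infinite order in the Galois group of the cyclotomic $\Z_p$-extension, so $\chi\mapsto Q_\qq(\chi(\qq))$ does not vanish identically on any component of the character variety. By Lemma \ref{lem:kummer}(iii), it therefore suffices to prove that $\nu_\m=0$ when $\m$ is deep and $\cG_\m$ has a critical character $\chi_0$ of type $\jj$. By Proposition \ref{prop:good}, it is enough to show that $\nu_\m(\chi)=0$ for each good character $\chi$. Let $(\mathfrak a_n)$ be the corresponding sequence of ideals.

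Let $\phi$ be the restriction of $\chi$ to $\OO_p^\times$, extended by zero to $F_p^\times$. It is a test function, and $\delta\phi$ is a product of functions on the groups $F_\pp^\times$. Fix $\varepsilon>0$. On $F_p^\times$, the character $\delta\chi_0$ is the product of $z^{\kk-\jj}$ and a locally constant character. By Theorem \ref{thm:density} with $\ii=\kk-\jj$, there is a locally constant, compactly supported function $\psi$ on $F_p^\times$ such that
\[
\|\delta(\phi-\chi_0\psi)\|\le\varepsilon .
\]

The function $\chi_0\psi$ is a test function. For large $n$ and $y\in\cG_{\m\mathfrak a_n}$, the function $[y,\chi_0\psi]$ is the product of $\chi_0$ and a locally constant function on $\cG_{\m\mathfrak a_n}$. It is thus a linear combination of critical characters of type $\jj$, and $\nu_{\m\mathfrak a_n}$ kills it. Admissibility, applied to $\phi-\chi_0\psi$, now gives
\[
\big|\nu_{\m\mathfrak a_n}([y,\phi])\big|\le\varepsilon
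\]
for all large $n$ and all $y$. On $\cG_{\m\mathfrak a_n}$ we have $\chi=\sum_y\chi(y)[y,\phi]$, where $y$ runs over representatives of $\Cl(\m\mathfrak a_n)$. By the ultrametric inequality,
\[
\Big|\nu_\m(\chi)\prod_{\qq\mid\mathfrak a_n}Q_\qq(\chi(\qq))\Big|=\big|\nu_{\m\mathfrak a_n}(\chi)\big|\le\varepsilon
\]
for all large $n$. The product tends to a non-zero limit that does not depend on $\varepsilon$. Hence $\nu_\m(\chi)=0$.
\end{proof}

\begin{rem}
The same argument, applied to $(\mu_\m)$ itself, approximates $\mu_\m(\chi)$ at a good character to any precision by an expression
\[
\prod_{\qq\mid\mathfrak a_n}Q_\qq(\chi(\qq))^{-1}\sum_y\chi(y)\,\mu_{\m\mathfrak a_n}\big([y,\chi_0\psi]\big).
\]
This is a finite linear combination of twisted $L$-values of $\Phi$ at the single critical point $\jj$.
\end{rem}

\section{Remarks on the hypotheses}\label{sec:remarks}

An admissible seminorm is invariant under $P(F_p)$. So for each polynomial $f$, the function equal to $f((z-b)/\varpi_\ff)$ on $b+\ff\OO_p$, and zero elsewhere, has seminorm $O(|\delta(\varpi_\ff)|^{-1})$. This is the usual growth bound on $\OO_p$. Definition \ref{def:admissible} is thus a refinement of that bound, transported to the ray class groups by letting $\m$ grow.

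The refinement is needed. Take $F=\Q(\sqrt[3]2)$, as in \cite[\S12]{BW}. The groups $\cG_\m$ all have the same two-dimensional Lie algebra, and every critical character is a finite order twist of a power of the cyclotomic character. Let $D$ be differentiation at the identity in a non-zero direction along which the cyclotomic character is constant. Then
\[
\nu_\m=D*\prod_{\qq\mid\m}Q_\qq([\varpi_\qq])
\]
is a non-zero Euler system, where $[\varpi_\qq]$ is the Dirac measure. It kills the critical characters of every type, and it has order one, uniformly in $\m$. So no condition that admits all systems of order one can give uniqueness, even with tame twists. By Theorem \ref{thm:main}, this system is not admissible.

Finally, the small slope hypothesis enters twice: in the existence of $\Psi$, and in Step 1 of Theorem \ref{thm:density}. At critical slope that step fails, and we do not prove uniqueness. Theorem \ref{thm:weight}, on the other hand, has no hypothesis on the slope, and applies to supercuspidal $\varrho$ as well.

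\end{document}
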